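\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title[Minimal blow up with a prescribed residue]{Minimal mass blow up with a prescribed residue\\ for the critical gKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

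\begin{abstract}
Martel, Merle and Rapha\"el proved that the equation $u_t+(u_{xx}+u^5)_x=0$ has, up to symmetries, exactly one finite time blow up solution of minimal mass. This solution tends weakly to zero at the blow up time. We extend their theorem to an arbitrary weak limit $u^*\in H^\infty$, with no smallness or decay assumption. We classify the solutions of the least possible mass $\|u^*\|_{L^2}^2+\|Q\|_{L^2}^2$ which blow up at a power speed, except for at most one resonant speed. A speed and an energy are realized if and only if an explicit scalar differential equation driven by $u^*$ has a solution with matching asymptotics, and the exponent exceeds $2/5$. The solution is then unique, or belongs to a single one parameter family.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns the mass critical generalized Korteweg--de Vries equation
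\begin{equation}\label{kdv}
u_t+(u_{xx}+u^5)_x=0,\qquad x\in\RR .
\end{equation}
Solutions are strong $H^1$ solutions in the sense of Kenig, Ponce and Vega \cite{KPV}. They conserve the mass $\int u^2$ and the energy $E(u)=\frac12\int u_x^2-\frac16\int u^6$. Let $Q=(3/\cosh^2 2x)^{1/4}$ be the ground state. Weinstein's inequality \cite{W83},
\begin{equation}\label{gn}
E(v)\ge \tfrac12\|v_x\|_{L^2}^2\big(1-\|v\|_{L^2}^4/\|Q\|_{L^2}^4\big),
\end{equation}
excludes blow up below the mass of $Q$.

\subsection{Minimal mass blow up}
At the mass of $Q$, the following is known.

\begin{theorem}[Martel, Merle, Rapha\"el \cite{MMR2}]\label{th:MMR}
There is a solution $S\in\mathcal C((0,+\infty),H^1)$ with $\|S\|_{L^2}=\|Q\|_{L^2}$ and $\|S_x(t)\|_{L^2}\sim\|Q'\|_{L^2}/t$ as $t\downarrow0$. Up to symmetries, it is the only solution of this mass which blows up in finite time.
\end{theorem}

Combet and Martel \cite{CM} obtained sharp asymptotics for $S$. Zhang, Liu and Li \cite{ZLL} recently proved that $S$ scatters forward in time, and classified all $L^2$ solutions with the mass of $Q$. See also \cite{SR} for soliton resolution at slightly larger mass.

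The weak limit of a solution at the blow up time is called its \emph{residue}. The residue of $S$ is zero. Radiation is known to produce speeds $t^{-\nu}$ other than the stable speed $t^{-1}$ of \cite{MMR1}. Solutions with $\nu>11/13$ were built in \cite{MMR3} from slowly decaying tails, and Manatova \cite{Man} reached all $\nu>1/2$. Martel and Pilod \cite{MP1,MP2} obtained blow up at a finite point, with $\nu=2/5$ and with $3/7<\nu<1/2$, by prescribing the residue. These are existence results for particular tails or residues.

For the Schr\"odinger equation, Bourgain and Wang \cite{BW} attached a flat residue to the minimal mass solution, and a conditional uniqueness result is proved in \cite{RSZ}. Prescribed residues are studied for other critical equations in \cite{JLR,KKO}.

Our aim is to prove both parts of Theorem \ref{th:MMR} for an arbitrary smooth residue, and hence at arbitrarily large mass.

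\subsection{Statement of the results}
Fix $u^*\in H^\infty(\RR)=\bigcap_jH^j(\RR)$, and let $z\in\mathcal C([0,T_0],H^\infty)$ be the solution with $z(0)=u^*$. Consider a solution $u\in\mathcal C((0,T],H^1)$ such that
\[
\|u_x(t)\|_{L^2}\to\infty\quad\text{and}\quad u(t)\rightharpoonup u^*\text{ in }L^2\qquad\text{as }t\downarrow0 .
\]
Solutions which agree near $t=0$ are identified. The mass of $u-z$ tends to $\|u\|_{L^2}^2-\|u^*\|_{L^2}^2$, and its energy is $o(\|u_x\|_{L^2}^2)$. By \eqref{gn},
\[
\|u\|_{L^2}^2\ge\|u^*\|_{L^2}^2+\|Q\|_{L^2}^2 .
\]
When equality holds, we call $u$ a \emph{minimal solution with residue $u^*$}. The variational characterization of $Q$ \cite{W86} then gives
\begin{equation}\label{bubble}
u(t,x)-z(t,x)=\pm\frac1{\la_u^{1/2}(t)}\big(Q+o_{H^1}(1)\big)\Big(\frac{x-x_u(t)}{\la_u(t)}\Big),
\qquad \la_u=\frac{\|Q'\|_{L^2}}{\|u_x\|_{L^2}} .
\end{equation}
We call $u$ \emph{positive} if the sign is $+$. The other sign is reached by $u\mapsto-u$. We say that $u$ \emph{blows up at $x_0$} if $x_u(t)\to x_0$, and that it has the \emph{speed $(\nu,\ell)$}, with $\nu,\ell>0$, if
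\[
\|u_x(t)\|_{L^2}\sim\frac{\|Q'\|_{L^2}}{\ell t^\nu}\qquad\text{as }t\downarrow0 .
\]
We shall see that a minimal solution with such a speed always blows up at some $x_0\in[-\infty,+\infty)$. Set
\[
\kappa=4/\|Q\|_{L^1}.
\]
The speed $(\nu,\ell)$ is \emph{resonant} if $\nu=1$ and $\frac\kappa2\int_{-\infty}^xu^*\sim\frac23(\ell|x|)^{-1/2}$ as $x\to-\infty$. Integrals of $u^*$ from $-\infty$ are improper integrals. A given residue has at most one resonant speed.

\begin{theorem}[Existence and uniqueness with a prescribed residue]\label{th:1}
Let $u^*\in H^\infty$, $x_0\in[-\infty,+\infty)$, $g_0\in\RR$, and let $(\nu,\ell)$ be a nonresonant speed. Let $\cM$ be the set of positive minimal solutions with residue $u^*$, speed $(\nu,\ell)$ and energy $E(u^*)+\kappa^{-2}g_0$ which blow up at $x_0$.

\noindent{\rm (i) Existence.} The set $\cM$ is nonempty if and only if $\nu>\frac25$ and the equation
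\begin{equation}\label{abel}
2\bar\mu'(x)=g_0\,\bar\mu^3(x)+\kappa\,u^*(x)
\end{equation}
has a positive solution $\bar\mu\in L^4(x_0,x_1)$, for some $x_1>x_0$, such that
\begin{equation}\label{crit}
\bar\mu^2(x)\sim\ell\Big(\int_{x_0}^x\bar\mu^4\Big)^\nu\qquad\text{as }x\downarrow x_0 .
\end{equation}

\noindent{\rm (ii) Uniqueness.} If $\cM$ is nonempty, it has exactly one element, unless
\begin{equation}\label{family}
\nu=1\text{ and }g_0>\ell/3,\qquad\text{or}\qquad\nu>1\text{ and }g_0>0 .
\end{equation}
In the cases \eqref{family} it is a curve. More precisely, there is a bijection $\theta\mapsto u_\theta$ from $\RR$ onto $\cM$ such that, on each compact interval of $\theta$, the map $\theta\mapsto u_\theta(t)\in L^2$ is continuous for small $t$.
\end{theorem}

No decay, no regularity beyond $H^1$ and no rate of convergence to the residue are assumed on the solution. If the residue decays fast on the left, the classification is the same as for $u^*=0$. Let $S_\ell(t,x)=\ell^{1/4}S(\ell^{3/2}t,\ell^{1/2}x)$.

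\begin{corollary}[Solutions of Bourgain--Wang type]\label{co:1}
Let $u^*\in H^\infty$ satisfy $u^*(x)=O(|x|^{-j})$ as $x\to-\infty$, for every $j$. For each sign, each $\ell>0$ and each $x_1\in\RR$, exactly one solution $u$ satisfies
\[
u(t)\mp S_\ell(t,\cdot-x_1)\to u^*\quad\text{in }L^2\text{ as }t\downarrow0 .
\]
These are the only minimal solutions with residue $u^*$ and a speed $(\nu,\ell)$ with $\nu>\frac12$.
\end{corollary}

For $\nu\le1$ the criterion can be read directly on the residue.

\begin{corollary}[Explicit criteria]\label{co:2}
In the setting of Theorem \ref{th:1}:

\noindent{\rm (i)} If $\nu=1$, then $\cM\ne\emptyset$ if and only if $x_0=-\infty$ and
\begin{equation}\label{nu1}
\frac\kappa2\int_{-\infty}^xu^*=\Big(1-\frac{g_0}\ell+o(1)\Big)(\ell|x|)^{-1/2}\qquad\text{as }x\to-\infty .
\end{equation}

\noindent{\rm (ii)} If $\frac25<\nu<1$, then $\cM\neq\emptyset$ if and only if $\frac\kappa2\int_{x_0}^xu^*$ is positive and in $L^4$ near $x_0$, and satisfies \eqref{crit}. There is then exactly one solution of each energy.

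\noindent{\rm (iii)} The exponents $\nu<\frac12$ are quantized. They occur exactly at the points $x_0\in\RR$ where $u^*(x)\sim c(x-x_0)^n$ with $c>0$ and $n\ge1$, and then $\nu=\frac{2n+2}{4n+5}$.
\end{corollary}

Every exponent $\nu\ge\frac12$ occurs with every $g_0$: choose a power or an exponential for $\bar\mu$, and define $u^*$ near $-\infty$ by \eqref{abel}.

When $u^*=0$, every minimal solution has a speed $(1,\ell)$ by \cite[Proposition 4.1]{MMR2}, and the curve of Theorem \ref{th:1} consists of the translates of $S_\ell$. For a general residue the power speed is a hypothesis. We do not treat other speeds, the resonant speed, or residues which are only in $H^1$.

\medskip
\noindent{\bf Notation.} We write $(\cdot,\cdot)$ for the $L^2$ scalar product, $\Lambda f=\frac12f+yf'$ and $Lf=-f''+f-5Q^4f$. The smooth cutoff $\chi$ takes values in $[0,1]$, vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. The integer $N$ is large, depending only on $\nu$. A constant $C$ in an \emph{exponent} depends on $\nu$ but never on $N$. Multiplicative constants may depend on $N$ and on the data of Theorem \ref{th:1}.

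\subsection{Strategy of the proof}\quad

{\bf step 1} Profiles. We construct to order $N$ a soliton moving through the background $z$. The first order is that of \cite{MMR1,MMR3}, and expansions of high order without background appear in \cite{CM}. A renormalized energy $g$ of the profile obeys a flux identity with a cancellation at leading order. This refines the almost conserved quantity found in \cite{MMR3}. With the position of the bubble as the independent variable, the modulation equations become an integrable perturbation of \eqref{abel}, where $\bar\mu^2$ is the scale.

{\bf step 2} Construction. We use a compactness argument in the spirit of \cite{Me}. In the cases \eqref{family}, one parameter is fixed by shooting.

{\bf step 3} Description of all minimal solutions. Dispersive estimates show that $u-z$ decays exponentially ahead of the bubble. A version of the energy--virial functional of \cite{MMR1}, with exponential weights as in \cite{Kato,PW}, then shows that $u$ follows the profile to order $N$. The necessary condition on $u^*$ is deduced from the modulation equations.

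{\bf step 4} Uniqueness. We compare the remainders of two solutions at the same time, and their parameters at the same position. The far left region is handled by the scale invariant weight introduced in \cite[Section 5]{MMR2}.

\section{Profiles and decomposition on a smooth background}

\subsection{Formal profiles}
Let $\cY$ be the space of smooth functions whose derivatives of all orders are bounded by polynomials times $e^{-|y|}$. We use the following facts from \cite[Section 2]{MMR1}. First, $LQ'=0$ and $L\Lambda Q=-2Q$, and every $f\in\cY$ orthogonal to $Q'$ lies in $L\cY$. Second, there is a function $P$ with
\[
P'\in\cY,\quad(LP)'=\Lambda Q,\quad P(+\infty)=0,\quad P(-\infty)=2/\kappa,\quad(P,Q)=\kappa^{-2}.
\]
Let $Y\in\cY$ be the even solution of $LY=5Q^4$. Then $L(1+Y)=1$, so that $(1+Y,Q)=-\frac12\int\Lambda Q=1/\kappa$.

Let $\cZ_n$ be the space of functions $f$ with $f^{(n+1)}\in\cY$ and $f(+\infty)=0$. At $-\infty$ such a function is exponentially close to a polynomial of degree at most $n$.

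We work with formal series in variables $b,p_0,p_1,\dots$, with $\deg b=1$ and $\deg p_j=j+1$. Put $F_+=\sum_jp_jy^j/j!$. Given a series $\cB=\sum_{n\ge2}\cB_n$, define a derivation $\cD$ by
\begin{equation}\label{Dp}
\cD b=\cB,\qquad \cD p_j=-(j+\tfrac12)bp_j+p_{j+1}-p_{j+3}-\partial_y^{j+1}(F_+^5)|_{y=0}.
\end{equation}
It raises the degree by at least one. The second relation says that $F_+$ solves
\begin{equation}\label{formal}
\cD V+b\Lambda V+(V_{yy}-V+V^5)_y=0 .
\end{equation}
Set $h=b+\kappa p_0$.

\begin{lemma}[Profiles and their energy]\label{le:profile}
There exist $\cB$ and $W=\sum_{n\ge1}W_n$ such that $V=Q+F_++W$ solves \eqref{formal}. Here $W_1=bP+p_0Y$, and $W_n$ is homogeneous of degree $n$ with coefficients in $\cZ_{n-1}$. Moreover, there is a series $\cE=-\kappa^{-2}h+(\deg\ge2)$ such that
\begin{equation}\label{flux}
\cJ:=\cD\cE+2b\cE=-\frac3\kappa\,bh\Big(p_1+\frac3{2\kappa}bh\Big)+(\deg\ge5),
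\end{equation}
and $\cJ$ has no linear term.
\end{lemma}

\begin{proof}
In degree one, \eqref{formal} reads $(LV_1)'=b\Lambda Q$, which holds for $V_1=bP+p_0(1+Y)$. Subtract the equation of $F_+$ from \eqref{formal}. In degree $n\geq 2$ we get
\[
\cB_nP-(LW_n)'=G_n,
\]
where $G_n$ depends only on the previous terms and has coefficients in $\cZ_{n-2}$. Choose $\cB_n=\kappa^2(G_n,Q)$. Then $H=\int_y^\infty(G_n-\cB_nP)$ has coefficients in $\cZ_{n-1}$ and is orthogonal to $Q'$. Let $H_0=\sum_{j\le n}H^{(2j)}$. The coefficients of $H-LH_0=H^{(2n+2)}+5Q^4H_0$ are in $\cY$ and orthogonal to $Q'$. Hence $LW_n=H$ can be solved in $\cZ_{n-1}$.

Let $\mathfrak e(V)=\frac12V_y^2-\frac16V^6$ and $G=V_{yy}+V^5$. Any solution of \eqref{formal} satisfies
\[
\cD\mathfrak e+2b\,\mathfrak e=\partial_y\mathfrak j,\qquad \mathfrak j(V)=(1-by)\mathfrak e(V)+\tfrac12G^2-V_yG_y .
\]
Let $F_-=\sum_jq_jy^j/j!$ be the polynomial part of $V$ at $-\infty$. It also solves \eqref{formal}, and $q_j$ starts in degree $j+1$. Define
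\begin{equation}\label{defE}
\cE=\int_0^\infty\big(\mathfrak e(V)-\mathfrak e(F_+)\big)+\int_{-\infty}^0\big(\mathfrak e(V)-\mathfrak e(F_-)\big).
\end{equation}
Its terms of degree $0$ and $1$ are $E(Q)=0$ and $-(V_1,Q)=-\kappa^{-2}h$. The local identity gives
\[
\cJ=\big[\mathfrak j(F_+)-\mathfrak j(F_-)\big]_{y=0}=\tfrac12(p_1^2-q_1^2)+(\deg\ge6),
\]
and this series has no linear term. In degree two, it yields $\cD h=-2bh+(\deg\ge3)$. Now $q_0=-p_0+\frac2\kappa h+(\deg\ge2)$. Since the $q_j$ obey the second relation in \eqref{Dp},
\[
q_1=\cD q_0+\tfrac12bq_0+(\deg\ge4)=-p_1-\tfrac3\kappa bh+(\deg\ge3).
\]
This proves \eqref{flux}.
\end{proof}

From now on $W$, $\cB$ and $\cE$ are truncated at degree $N$. The polynomial $\cJ=\cD\cE+2b\cE$ still satisfies \eqref{flux}, and its linear terms have degree larger than $N$.

\subsection{Geometrical decomposition}
Fix $\nu>\frac13$ and $\ell>0$. For parameters $\Gamma=(\la,\sigma,b)$ and a time $t$, set
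\[
\mu=\la^{\frac12},\quad p_j=\la^{j+\frac12}\partial_x^jz(t,\sigma),\quad
\delta=(b^2+p_0^2+\la^{\frac54})^{\frac12},\quad g=\kappa^2\la^{-2}\cE .
\]
A variable of degree $n$ is $O(\delta^n)$. Hence $\tilde W(y)=\chi(\delta y)W(y)$ satisfies
\[
\|\tilde W\|_{W^{1,\infty}}+\|\tilde W_y\|_{L^2}+\|\tilde W\|_{L^2}^2\lesssim\delta .
\]
Let $U=\la^{-1/2}(Q+\tilde W)((x-\sigma)/\la)$. We measure the remainder at the prescribed scale:
\[
\la_0=\ell t^\nu,\qquad s=-\frac{t^{1-3\nu}}{(3\nu-1)\ell^3},\qquad
\frac{ds}{dt}=\frac1{\la_0^3},\qquad\omega=\frac{(\la_0)_s}{\la_0}=\frac\nu{(3\nu-1)|s|}.
\]
We write
\begin{gather}
u=z+U+\la_0^{-1/2}\eta(s,y),\qquad y=(x-\sigma)/\la_0,\label{dec}\\
(\eta,\Lambda Q)=(\eta,y\Lambda Q)=(\eta,Q)=0 .\label{orth}
\end{gather}
The matrix of scalar products of $\Phi^0=(\Lambda Q,Q',-P)$ with $(\Lambda Q,y\Lambda Q,Q)$ is triangular and invertible. Suppose that $t$ is small and that $u-z$, rescaled by $\la_0$, is close in $H^1$ to a translate of $Q$. The implicit function theorem then provides a unique such decomposition with $\la/\la_0-1$, $b$ and $\|\eta\|_{H^1}$ small, and $\Gamma$ is $\mathcal C^1$ in time.

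Define the modulation errors and the velocity
\[
\alpha=(\alpha_\la,\alpha_\sigma,\alpha_b)=(\la^2\la_t+b,\ \la^2\sigma_t-1,\ \la^3b_t-\cB),\qquad
\rho=\frac{\sigma_s}{\la_0}=\frac{\la_0^2}{\la^2}(1+\alpha_\sigma).
\]
When $\alpha=0$, the operator $\la^3\frac d{dt}$ acts on $b$ and the $p_j$ as $\cD$. In general,
\begin{equation}\label{gt}
g_t=\kappa^2\la^{-5}\big(\cJ+O(|\alpha|)\big).
\end{equation}
Let $\cV(y)=\la_0^{1/2}(z+U)(t,\sigma+\la_0y)$. Then
\begin{equation}\label{eqeta}
\eta_s=(L\eta)_y+\omega\Lambda\eta+(a\eta)_y+\alpha\cdot\Phi+f,
\end{equation}
with $a=\rho-1+5Q^4-5\int_0^1(\cV+r\eta)^4dr$ and $f=\Psi$. Here $\Phi(t,\Gamma)$ comes from the derivatives of $U$ in $\Gamma$, and $-\Psi(t,\Gamma)$ is the rescaled error of $z+U$ in \eqref{kdv} when $\alpha=0$.

With the constant $B\ge100$ of Lemma \ref{le:mono} below, let
\[
\|\eta\|_n^2=\sum_{j\le n}\int(\partial_y^j\eta)^2e^{y/B}dy .
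\]
Where the cutoff equals one, Lemma \ref{le:profile} and Taylor's formula for $z$ bound the error by $\delta^{N+1}\min(1,e^{-y/2})$ times a polynomial in $y$. Elsewhere the weight is $O(e^{-c/\delta})$. The same argument applies to derivatives in $\Gamma$. Therefore
\begin{equation}\label{Psi}
\|\Psi\|_0\lesssim\delta^N,\qquad\|\partial_\Gamma\Psi\|_0\lesssim\la^{-C}\delta^N,\qquad
\|\Phi-\Phi^0\|_0\lesssim\delta+|\la/\la_0-1| .
\end{equation}
Moreover $\Phi$, $\partial_\Gamma\Phi$ and $\partial_\Gamma\Psi$ are $O(\la^{-C})$ both in $L^2$ and in $\|\cdot\|_0$, and $\partial_\Gamma\cV=O(\la^{-C})$ in $W^{1,\infty}$. Differentiating \eqref{orth} gives $|\alpha|\lesssim\|\eta\|_{L^2}+\delta^N$. In particular, $\rho-1$ and $\|a\|_{L^\infty}+\|a_y\|_{L^2}$ are small.

\subsection{Monotonicity functional}
The next lemma is proved in Appendix \ref{app:B}.

\begin{lemma}[Weighted Lyapunov estimate]\label{le:mono}
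There are universal constants $B\ge100$, $c,d_0>0$ and a quadratic form $\cF$ such that $\cF(\eta)\approx\|\eta\|_1^2$ under \eqref{orth}, with the following property. Let $\eta$ satisfy \eqref{orth} and an equation of the form \eqref{eqeta}, with $\omega>0$ and
\[
\omega+\|a\|_{L^\infty}+\|a_y\|_{L^2}+\|\Phi-\Phi^0\|_0\le d_0 .
\]
Assume that $\eta\in\mathcal C(H^1)$ and $e^{y/B}\eta\in L^\infty_{\rm loc}(L^2)$. Then $|\alpha|\lesssim\|\eta\|_0+\|f\|_0$, and
\[
\cF_s+c\|\eta\|_2^2\lesssim\|f\|_0^2+e^{-c/\omega}\int_{y<0}(\eta_y^2+\eta^2)e^{y/(2B)} .
\]
\end{lemma}

Exponential decay of $u-z$ on the right is propagated forward in time by Kato's argument \cite{Kato}; see \eqref{katow}. The last assumption thus only needs to be checked at the initial time, or near $t=0$.

For the remainder in \eqref{dec} we get $\cF_s+c\cF\lesssim\delta^{2N}$ and $|\alpha|\lesssim\cF^{1/2}+\delta^N$. Also $|\delta_s|\lesssim\delta^2+|\alpha|$. Hence, for a large constant $K$ and for small $\delta$,
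\begin{equation}\label{slave}
(\cF-K\delta^{2N})_s\le-\tfrac c2(\cF-K\delta^{2N}).
\end{equation}

\subsection{The reduced system}
We use $\sigma$ as the independent variable, and write $'=d/d\sigma$ for the parameters. When $\alpha=0$,
\begin{equation}\label{red}
t'=\mu^4,\qquad2\mu'=-b/\mu,\qquad g'=\kappa^2\mu^{-6}\cJ .
\end{equation}
We call \emph{clock} a positive $\mathcal C^1$ function $\tau$ on an interval $(x_0,x_1)$ such that
\[
\tau\to0\quad\text{and}\quad\tau'\sim m^4\quad\text{as }x\downarrow x_0,\qquad\text{where }m:=(\ell\tau^\nu)^{1/2}.
\]
For example, \eqref{crit} says that $\int_{x_0}^x\bar\mu^4$ is a clock and $\bar\mu\sim m$. For any clock, $x_0=-\infty$ if and only if $\nu\ge\frac12$. Moreover
\begin{equation}\label{clock}
\frac{m'}m\sim\frac\nu2\ell\tau^{\nu-1}m^2,\qquad\text{and}\qquad
\int_{x_0}^xm^3\sim\frac{2\tau^{1-\nu}m}{(2-\nu)\ell}\quad\text{if }\nu\le1 .
\end{equation}
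Two solutions of \eqref{abel}--\eqref{crit} are equivalent at $x_0$. For $\nu\neq\frac12$ this follows by integrating $\tau'\sim\ell^2\tau^{2\nu}$. For $\nu=\frac12$, both are equivalent to $\frac\kappa2\int_{x_0}^xu^*$ by \eqref{clock}. All estimates below are meant near $x_0$.

\begin{lemma}[Size of the background]\label{le:flat}
Given a clock, suppose that two functions $\mu(x)\sim m(x)$ and $t(x)$ satisfy
\begin{equation}\label{rough}
0\le t\le2\tau,\qquad|t'|\lesssim m^4,\qquad2\mu'=\kappa z(t(x),x)+O(m).
\end{equation}
{\rm (i)} If $\nu\ge\frac12$, then $\sup_{0\le t\le2\tau(x)}|\partial_x^jz(t,x)|\lesssim_{j,\epsilon} m^{1-\epsilon}(x)$ for all $j$ and $\epsilon>0$.

\noindent{\rm (ii)} If $\nu<\frac12$, then $u^*\sim c(x-x_0)^n$ with $c>0$ and an integer $n\ge0$, and $\nu=\frac{2n+2}{4n+5}$. If $\nu>\frac25$, then $\sup_{0\le t\le2\tau(x)}|z(t,x)|\lesssim m^{1/2}(x)$.
\end{lemma}

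A solution of \eqref{abel}--\eqref{crit} satisfies \eqref{rough} with $t(x)=0$.

\begin{proof}
(i) Here $m'/m$ is bounded. By \eqref{rough}, a primitive of $z(t(x),\cdot)$ is $O(m(x))$ on $[x-1,x+1]$. All derivatives of $z$ are bounded, so interpolation proves the claim at the time $t(x)$. By \eqref{kdv}, the same bound holds there for all time derivatives. Expand in $t$ to an order $i$ such that $\tau^i\le m$.

(ii) We have $z=u^*+O(\tau)$ and $\tau\lesssim m$. Integration of \eqref{rough} gives $\frac\kappa2\int_{x_0}^xu^*\sim m\sim c_1(x-x_0)^{\nu/(2-4\nu)}$ with $c_1>0$. Since $u^*$ is smooth, the exponent is an integer $n+1\geq1$. If $\nu>\frac25$, then $n\ge1$, and so $2n\ge n+1$.
\end{proof}

We also use the majorant
\[
\zeta(x)=\sup_{x'\in\RR}\ \sup_{0\le t\le T_0}\ e^{-|x-x'|}\sum_{j\le2N}|\partial_x^jz(t,x')| .
\]
It satisfies $\zeta(x)\le e^{|x-x'|}\zeta(x')$. The Sobolev inequality on the rectangles $[0,T_0]\times[i,i+1]$ shows that $\zeta\in L^2\cap L^\infty$. For $\nu>\frac25$ we set
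\[
\begin{aligned}
&\epsilon=\tfrac1{5\nu},\quad\xi=\min(\zeta,m^{1-\epsilon})+m^3,\quad k=\xi^2+m^{4-5\epsilon}&&\text{if }\nu\ge\tfrac12,\\
&\epsilon=\tfrac12,\quad k=m&&\text{if }\nu<\tfrac12 .
\end{aligned}
\]
In both cases $\epsilon\le\frac12$, $m^{4-5\epsilon}\le k$, and $k$ is integrable near $x_0$.

Let $d>0$ be a small constant. Implicit constants do not depend on it. Let $\Omega$ be the set of $(\sigma,\mu,t,g)$ with $\sigma$ near $x_0$ and
\[
|\mu/m(\sigma)-1|+|t/\tau(\sigma)-1|\le20d,\qquad|g-g_0|\le1 .
\]
On $\Omega$, the relation $\kappa^2\cE=g\mu^4$ determines the small parameter $b$ as an analytic function of $g\mu^4$ and the $p_j$. A function on $\Omega$ is called $\cO(\phi(\sigma))$ if it is $O(\phi)$ together with its images under $m\partial_\mu$, $\tau\partial_t$ and $\partial_g$.

\begin{lemma}[Normal form]\label{le:normal}
Let $\nu>\frac25$, and assume the hypothesis of Lemma \ref{le:flat}. On $\Omega$, a variable of degree $n$ is $\cO(m^{3n/2})$, and $\delta\approx m^{5/4}$. There is a function $\tilde\mu=\mu+\cO(m^{1+c})$, with $c>0$, such that \eqref{red} implies
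\begin{equation}\label{normal}
t'=\mu^4,\qquad2\tilde\mu'=g\mu^3+\kappa u^*(\sigma)+\cO(mk),\qquad g'=\cO(m^{2-3\epsilon}k).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu<\frac12$. Then $p_0=\cO(m^{3/2})$ and $p_j=\cO(m^{2j+1})$. Hence $b=\cO(m^{3/2})$ and $h=-g\mu^4+\cO(m^3)$. By \eqref{flux}, $\cJ=\cO(m^{15/2})$. This gives \eqref{normal} with $\tilde\mu=\mu$.

Let $\nu\ge\frac12$. By Lemma \ref{le:flat}, a variable of degree $n$ is $\cO(m^{2n-1}\xi)$. A nonlinear monomial of degree $n$ is therefore $\cO(m^{2n-2-(n-2)\epsilon}\xi^2)$. Since $m^3\le\xi$, there is a constant $\kappa_1$ such that
\[
h=-g\mu^4-\kappa_1p_1+\cO(m^2\xi^2)=\cO(m^{4-2\epsilon}).
\]
By \eqref{flux}, $\cJ=\cO(m^{8-3\epsilon}\xi^2)$, which gives the law of $g$. Also
\[
2\mu'=g\mu^3+\kappa z+\kappa_1\mu^2z_x+\cO(m\xi^2),
\]
where $z$ is evaluated at $(t,\sigma)$. Let $Z=-\int_0^t(z_{xx}+z^5)dt'$, so that $z=u^*+Z_x$ and $Z=\cO(\tau\xi)$. Take $\tilde\mu=\mu-\frac\kappa2Z-\frac{\kappa_1}2\mu^2z$. The remaining terms in $\tilde\mu'$ are multiples of $\mu^4Z_t$, $\mu\mu'z$ and $\mu^6z_t$, which are $\cO(m\xi^2)$. Finally, $\tau m^{-\epsilon}$ is a constant times a positive power of $m$.
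\end{proof}

The linearization of \eqref{abel}, measured relative to $m$, has the coefficient
\[
\gamma=\tfrac32g_0m^2-m'/m .
\]
Assume that $(\nu,g_0)\ne(1,\ell/3)$. By \eqref{clock}, $|\gamma|\approx|g_0|m^2+m'/m$, and so $\int_{x_0}|\gamma|=\infty$. Moreover $\gamma>0$ in the cases \eqref{family}, and $\gamma<0$ otherwise.

Suppose that $D'=\tilde\gamma D+o(|\gamma|)+O(k)$ on $[x_-,x_+]$, with $\tilde\gamma/\gamma\ge\frac12$. Variation of constants gives
\begin{equation}\label{scalar}
|D(x)|\le\varpi(x)+
\begin{cases}
|D(x_-)|\exp\big(-\frac12\int_{x_-}^x|\gamma|\big)&\text{if }\gamma<0,\\[2pt]
|D(x_+)|\exp\big(-\frac12\int_x^{x_+}\gamma\big)&\text{if }\gamma>0,
\end{cases}
\end{equation}
where $\varpi$ is independent of $x_\pm$ and tends to $0$ at $x_0$.

\begin{lemma}[Correction of approximate solutions]\label{le:shadow}
Let $(\nu,g_0)\ne(1,\ell/3)$. Suppose that $\mu_1\sim m$ satisfies
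\begin{equation}\label{approx}
2\mu_1'=g_0\mu_1^3+\kappa u^*+O(mk)+o(|g_0|m^3).
\end{equation}
Then \eqref{abel} has a solution $\bar\mu\sim m$, and this solution satisfies \eqref{crit}.
\end{lemma}

\begin{proof}
Write $\bar\mu=\mu_1+mD$. As long as $D$ is small, its equation has the form above. If $\gamma>0$, solve it backward from $D(x_+)=0$, with $x_+$ near $x_0$. If $\gamma<0$, solve it forward from $D(x_-)=0$, and let $x_-\to x_0$ along a subsequence. In both cases $|D|\le\varpi$ by \eqref{scalar}.
\end{proof}

When $\nu=1$, we have $m\sim(\ell|x|)^{-1/2}$, and integration of \eqref{approx} gives \eqref{nu1} for any value of $g_0$. Thus, \emph{at a nonresonant speed, \eqref{approx} implies $(\nu,g_0)\neq(1,\ell/3)$.}

\subsection{Trapped solutions}
Let $\nu>\frac25$, let the speed be nonresonant, and let $\bar\mu$ solve \eqref{abel}--\eqref{crit}. Use the clock $\tau=\int_{x_0}^x\bar\mu^4$ and set
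\[
D=(\tilde\mu-\bar\mu)/m,\qquad\text{so that}\qquad\mu/m=1+D+o(1).
\]
A solution is \emph{trapped} on an interval of positions if, while $\sigma$ runs through this interval, it has the decomposition \eqref{dec} with parameters in $\Omega$ and
\begin{equation}\label{trap}
\begin{gathered}
|D|\le d,\qquad|t/\tau-1|\le10d,\qquad|g-g_0|\le m^{2-3\epsilon},\\
\|\eta\|_1\le m^N,\qquad\|\eta\|_{L^2}\le d,\qquad\|\eta_y\|_{L^2}\le m^{3/2}.
\end{gathered}
\end{equation}
All intervals lie in $(x_0,\sigma_0]$. We first choose $d$ small, and then $\sigma_0$ close to $x_0$. For trapped solutions, $o(1)$ means a quantity which tends to $0$ as $\sigma\downarrow x_0$, uniformly in the solution.

A trapped solution satisfies $|\la/\la_0-1|\lesssim d$ and $|\alpha|\lesssim m^N$. Hence \eqref{normal} holds up to errors $O(m^{N-C})$. So does the equation
\begin{equation}\label{eqD}
D'=-\frac{m'}mD+\frac{g\mu^3-g_0\bar\mu^3}{2m}+\cO(k).
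\end{equation}
It follows that $D'=\gamma(1+O(d))D+o(|\gamma|)+O(k)$, and \eqref{scalar} applies.

\begin{lemma}[Conservation laws]\label{le:cons}
{\rm (i)} If $u$ is trapped on $[\sigma_1,\sigma]$, then $\|\eta\|_{L^2}^2(\sigma)=\|\eta\|_{L^2}^2(\sigma_1)+o(1)$.

\noindent{\rm (ii)} If the parameters are in $\Omega$, $\|\eta\|_{H^1}\le2d$ and $\|\eta\|_1\le m^N$, then
\begin{equation}\label{energy}
E(u)-E(u^*)-\kappa^{-2}g=\big(\tfrac12+O(d)\big)\la_0^{-2}\|\eta_y\|_{L^2}^2+O(\|\eta\|_{L^2})+o(1).
\end{equation}
\end{lemma}

\begin{proof}
(i) We have $\|u-z\|_{L^2}^2=\|Q\|_{L^2}^2+\|\eta\|_{L^2}^2+o(1)$. Suppose that $x_0=-\infty$. Then $\|z\|_{L^2(x<\sigma)}=o(1)$ and $\|\eta\|_{L^2(y>0)}=o(1)$, so $(z,u-z)=o(1)$, and conservation of mass proves the claim. If $x_0$ is finite, we use instead
\begin{equation}\label{massw}
\Big|\frac d{dt}\|u-z\|_{L^2}^2\Big|=2\Big|\int z_x\big(u^5-z^5-5z^4(u-z)\big)\Big|\lesssim\la_0^{-3/2},
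\end{equation}
which is integrable since $\nu<\frac12$.

(ii) Rescale by $\la$ around $\sigma$. Then $z$ becomes a function $F$, and $u$ becomes $Q+F+\varepsilon$, where $\varepsilon=\tilde W+\tilde\eta$ and $\tilde\eta$ is a dilate of $\eta$. Near the soliton, $F+\varepsilon$ has size $m^{3/2}$, so the localized cubic terms are $O(m^{9/2})=o(\la^2)$. Thus
\[
\la^2E(u)=-(V_1+V_2,Q)-\tfrac52\int Q^4V_1^2+E(F+\varepsilon)+o(\la^2).
\]
Since $\|F_{yy}\|_{L^2}+\|F^5\|_{L^2}\lesssim\la^2$,
\[
E(F+\varepsilon)=\la^2E(u^*)+\tfrac12\int\varepsilon_y^2+O\Big(\la^2\|\varepsilon\|_{L^2}+\int\varepsilon^6\Big).
\]
We have $\int\varepsilon^6\lesssim m^9/\delta+d^4\|\eta_y\|_{L^2}^2$. Using $\delta\approx m^{5/4}$, we also find
\[
\|(\tilde W-W_1)_y\|_{L^2}\lesssim m^{3/2}\delta^{1/2}+\sum_{2\le n\le N}m^{3n/2}\delta^{3/2-n}=o(\la).
\]
The scalar product of $(\tilde W-W_1)_y+\tilde\eta_y$ with the localized function $(W_1)_y=(V_1)_y$ is $O(m^{9/2})$. Finally, \eqref{defE} gives
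\[
\cE=-(V_1+V_2,Q)+\tfrac12\int\big((V_1)_y^2-5Q^4V_1^2\big)+O(m^{9/2}).
\]
These estimates prove \eqref{energy}.
\end{proof}

\section{Construction of minimal solutions}

\begin{proposition}[Existence]\label{pr:exist}
Let $\nu>\frac25$, let the speed be nonresonant, and let $\bar\mu$ solve \eqref{abel}--\eqref{crit}. For every $\sigma_0$ close to $x_0$, some $u\in\cM$ is trapped on $(x_0,\sigma_0]$. If $\gamma>0$, the value $D(\sigma_0)\in[-d/4,d/4]$ can be prescribed.
\end{proposition}

\begin{proof}
{\bf step 1} Bootstrap. Let $\sigma_n\downarrow x_0$ and $D_n\in[-d,d]$. At the time $t_n=\tau(\sigma_n)$, choose the parameters for which $\sigma=\sigma_n$, $D=D_n$ and $g=g_0$. Let $u_n$ be the solution with $u_n(t_n)=z+U$, so that $\eta=0$ initially.

As long as $u_n$ is trapped, every bound in \eqref{trap} except the first is strictly improved:
\begin{itemize}
\item \eqref{slave} gives $\|\eta\|_1\lesssim m^{5N/4}$;
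\item \eqref{normal} gives $|g-g_0|=o(m^{2-3\epsilon})$ and $|t/\tau-1|\le5d$;
\item Lemma \ref{le:cons}(i) gives $\|\eta\|_{L^2}=o(1)$;
\item \eqref{energy} at $t_n$ gives $E(u_n)\to E(u^*)+\kappa^{-2}g_0$, and at later times it gives $\|\eta_y\|_{L^2}\lesssim m^2$.
\end{itemize}
Hence $u_n$ stays trapped until $\sigma=\sigma_0$ or $|D|=d$. We may assume that $\varpi\le d/10$.

{\bf step 2} Choice of $D_n$. If $\gamma<0$, take $D_n=0$. Then $|D|\le\varpi$ by \eqref{scalar}.

Let $\gamma>0$. If $D$ reaches $\pm d$ on $[\sigma_n,\sigma_0]$, stop there and put $\Xi(D_n)=\pm d/2$. Otherwise let $\Xi(D_n)$ be the point of $[-d/2,d/2]$ closest to $D(\sigma_0)$. By \eqref{scalar}, once $|D|\ge\frac9{10}d$, it stays above $\frac8{10}d$. Together with continuous dependence on the data, this shows that $\Xi$ is continuous. Since $\Xi(\pm d)=\pm d/2$, we can choose $D_n$ so that $u_n$ is trapped on $[\sigma_n,\sigma_0]$ with the prescribed value of $D(\sigma_0)$. By \eqref{scalar} again, $D=o(1)$ uniformly in $n$.

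{\bf step 3} Passing to the limit. Away from $t=0$, the $u_n$ are bounded in $H^1$ and their parameters are uniformly Lipschitz. The flow is weakly continuous under such bounds, because the space-time estimates of \cite{KPV} pass to weak limits; see also \cite[Appendix D]{MM}. A subsequence therefore converges weakly in $H^1$, at each time, to a solution $u$, and the parameters converge.

The limit is trapped on $(x_0,\sigma_0]$, with $D\to0$ and $\|\eta\|_{H^1}\to0$. Hence $\mu\sim m$, $t\sim\tau$ and $\la\sim\la_0$. So $u$ is a positive minimal solution with residue $u^*$ and speed $(\nu,\ell)$ which blows up at $x_0$.

The masses of the $u_n$ tend to $\|u^*\|_{L^2}^2+\|Q\|_{L^2}^2$, which is the mass of $u$. The convergence is thus strong in $L^2$ and in $L^6$, and $E(u)\le E(u^*)+\kappa^{-2}g_0$. Letting $t\to0$ in \eqref{energy} gives the reverse inequality.
\end{proof}

\section{Sharp description of minimal blow up}

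\begin{proposition}[Every minimal solution is trapped]\label{pr:sharp}
Let $u$ be a positive minimal solution with residue $u^*$ and nonresonant speed $(\nu,\ell)$. Then $\nu>\frac25$, the solution blows up at some $x_0\in[-\infty,+\infty)$, and $g$ has a finite limit $g_0$. With these values, \eqref{abel}--\eqref{crit} has a solution. For any such solution $\bar\mu$, $u$ is trapped on $(x_0,\sigma_0]$ when $\sigma_0$ is close to $x_0$.
\end{proposition}

Constants in this section may depend on $u$. The usual modulation of \eqref{bubble} in scale and position gives a scale $\la\sim\la_u$ with $\la^2\la_t\to0$. Hence $\la_u^3=o(t)$ and $\nu>\frac13$. The decomposition \eqref{dec} therefore holds for small $t$, with
\[
\la/\la_0\to1,\qquad b\to0,\qquad\|\eta\|_{H^1}\to0,\qquad\rho\to1 .
\]
Since $\sigma_t\sim\la_0^{-2}$, the position $\sigma$ has a limit $x_0$, and $\tau(\sigma)=t(\sigma)$ is a clock with $m^2=\la_0$. We use this clock until the last step. The next lemma is proved in Appendix \ref{app:A}.

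\begin{lemma}[Decay on the right]\label{le:decay}
For $|s|$ large,
\[
\int\eta^2(s)e^{2y/B}+\int_{s-1}^s\int\eta_y^2e^{2y/B}\lesssim1 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pr:sharp}]
{\bf step 1} Control of the remainder. By Lemma \ref{le:decay}, $\cF$ is bounded along a sequence $s_n\to-\infty$. Integrating \eqref{slave} from $s_n$, we get
\begin{equation}\label{apriori}
\|\eta\|_1+|\alpha|\lesssim\delta^N .
\end{equation}

{\bf step 2} First bound on $b$. Let $\beta=\omega+m(m+\zeta(\sigma))$. We claim that $|b|\lesssim\beta$. We have $|p_j|\lesssim\beta^{j+1}$ and $\delta\lesssim|b|+m$. Hence
\[
|b_s|+\Big|\frac{\la^3}{\la_0^3}\frac{\la_s}\la+b\Big|\lesssim b^2+\beta^2 .
\]
Suppose that $|b(s_n)|/\beta(s_n)\to\infty$ with $s_n\to-\infty$. Consider $[s_n,s_n+c/|b(s_n)|]$ for a small fixed $c$. Its length is $o(|s_n|)$, and $\sigma$ moves by $o(1)$ on it. So $\la_0$ and $\beta$ change by factors $1+o(1)$, and $b/b(s_n)$ stays in $[\frac12,2]$. Then $\log\la$ changes by at least $c/3$, which contradicts $\la\sim\la_0$.

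A variable of degree $n$ is therefore $O(\beta^n)$. By \eqref{flux} and \eqref{gt},
\begin{equation}\label{g1}
|g_s|\lesssim\beta^4\la_0^{-2},\qquad h=-g\mu^4+O(\beta^2).
\end{equation}

{\bf step 3} Rough law for the scale. Note that $\omega\approx t^{3\nu-1}$. Suppose that $\nu<\frac25$. Then $m=o(\omega)$, and \eqref{g1} gives $|g|\lesssim\omega^3\la_0^{-2}$ and $h=O(\omega^2)$. Hence $b=o(\omega)$ and $\la_s/\la=o(\omega)$, which contradicts $\la\sim\la_0$.

Thus $\nu\ge\frac25$ and $\omega\lesssim m$. If $\nu\ge\frac12$, then $\omega\lesssim m^2$. In all cases $\beta/m\in L^4\cap L^\infty$ near $x_0$. Now $|g'|\lesssim m^{-2}(\beta/m)^4$ and $m$ is increasing. Integration from a fixed position gives $|g|\lesssim m^{-2}$. Consequently
\begin{equation}\label{h2}
h=O(m^2),\qquad2\mu'=\kappa z(t(\sigma),\sigma)+O(m),
\end{equation}
and Lemma \ref{le:flat} applies.

{\bf step 4} Exclusion of $\nu=\frac25$. In this case $u^*(x_0)>0$ and $p_0\approx\delta\approx m\approx\sigma-x_0$. By \eqref{flux} and \eqref{h2}, $|g'|\lesssim1/m$, so $|g|\lesssim|\log m|$.

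Let $v$ and $w$ be $u$ and $u-z$ rescaled by $\la$ around $\sigma$, and let $R=10|\log m|$. On $y>-R$ the cutoff equals one, and the remainder is $O(m^5)$ in $H^1$ by \eqref{apriori}. The terms of degree at most three in $\int_{-R}^\infty\mathfrak e(v)$ are those of \eqref{defE}, up to $O(m^5)$. The other terms are bounded by $m^4$ times a power of $R$. Hence $\int_{-R}^\infty\mathfrak e(v)=O(m^{7/2})$. By conservation of energy, $\int_{-\infty}^{-R}\mathfrak e(v)=O(m^{7/2})$.

By \eqref{massw}, $\int w^2=\int Q^2+O(m^2)$, and so $\int_{y<-R}w^2\lesssim m$. The rescaled background $F=v-w$ satisfies $\int(F_y^2+F^6)\lesssim m^4$. The Gagliardo--Nirenberg inequality on the half line now gives $\int_{y<-R}w_y^2\lesssim m^{7/2}$. Therefore $w^2(-R)\lesssim m^{9/4}$. But
\[
w(-R)=\tfrac2\kappa b+o(m)=-2p_0+o(m),
\]
which is a contradiction.

{\bf step 5} Sharp laws. Now $\nu>\frac25$. By Lemma \ref{le:flat} and \eqref{h2}, a variable of degree $n$ is $O(m^{(2-\epsilon)n})$. Hence $|h|\lesssim(1+|g|)m^{4-2\epsilon}$, and \eqref{flux} gives
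\[
|g'|\lesssim(1+|g|)\,m^{4-5\epsilon}.
\]
The last factor is integrable, so $g$ has a finite limit $g_0$. The parameters thus lie in $\Omega$, and \eqref{normal} holds up to $O(m^{N-C})$. We obtain $|g-g_0|=o(m^{2-3\epsilon})$, and then $\tilde\mu$ satisfies \eqref{approx}. Since the speed is nonresonant, Lemma \ref{le:shadow} provides a solution $\bar\mu\sim m$ of \eqref{abel}--\eqref{crit}.

Any solution of \eqref{abel}--\eqref{crit} is equivalent to this one. With its clock, $D\to0$ and $t/\tau\to1$. Finally, \eqref{apriori} gives $\|\eta\|_1\lesssim m^{5N/4}$, and \eqref{energy} gives $\|\eta_y\|_{L^2}\lesssim m^2$. So \eqref{trap} holds near $x_0$.
\end{proof}

\section{Uniqueness}

\subsection{Bounds on the difference}
Let $u_1,u_2$ be positive minimal solutions with residue $u^*$ and speed $(\nu,\ell)$, both trapped on $(x_0,\sigma_0]$ for the same $g_0$ and $\bar\mu$. We measure the distance of their parameters at equal times and at equal positions:
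\[
\Delta(t)=|\Gamma_1(t)-\Gamma_2(t)|,\qquad
A(\sigma)=\sup_{(x_0,\sigma]}\Big(|D_1-D_2|+\frac{|t_1-t_2|}\tau+|g_1-g_2|\Big).
\]
In estimates at equal times, $m$ stands for the comparable quantity $\la_0^{1/2}(t)$, and $t\le\min_it_i(\sigma_0)$.

\begin{proposition}[Bounds on the difference]\label{pr:diff}
Let $\sigma_0$ be close to $x_0$, independently of $u_1,u_2$. If $\gamma<0$, then $u_1=u_2$. If $\gamma>0$, then for $\sigma\le\sigma_0$,
\begin{gather}
A(\sigma)\lesssim|D_1-D_2|(\sigma),\qquad\Delta+\|\eta_1-\eta_2\|_1\lesssim m^{-C}A(\sigma_0),\label{lip}\\
A(\sigma_0)\lesssim A(\sigma)\exp\Big(2\int_\sigma^{\sigma_0}\gamma\Big).\label{lower}
\end{gather}
\end{proposition}

\begin{proof}
{\bf step 1} The remainders at equal times. The difference $\eta=\eta_1-\eta_2$ satisfies \eqref{orth} and \eqref{eqeta}, with $\alpha=\alpha_1-\alpha_2$ and
\begin{align*}
a&=\rho_1-1+5Q^4-\tilde a,\qquad\tilde a=5\int_0^1(\cV_1+\eta_2+r\eta)^4dr,\\
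\Phi&=\Phi_1+\big(0,\la_0^2\la_1^{-2}\partial_y\eta_2,0\big),\\
f&=\Psi_1-\Psi_2+\alpha_2\cdot(\Phi_1-\Phi_2)+(1+\alpha_{2,\sigma})\la_0^2(\la_1^{-2}-\la_2^{-2})\partial_y\eta_2\\
&\quad-\partial_y\big[(\cV_1+\eta_2)^5-\cV_1^5-(\cV_2+\eta_2)^5+\cV_2^5\big].
\end{align*}
By \eqref{Psi}, the bounds which follow it, and \eqref{trap},
\[
\|f\|_0\lesssim m^{N-C}\Delta,\qquad\|f\|_{L^2}\lesssim m^{-C}\Delta .
\]
Lemma \ref{le:mono} gives $|\alpha|\lesssim\|\eta\|_0+m^{N-C}\Delta$ and
\begin{equation}\label{near}
\cF_s+c\|\eta\|_2^2\lesssim m^{2N-C}\Delta^2+e^{-c|s|}\int(\eta_y^2+\eta^2)e^{\la_0y}.
\end{equation}
Let $\cG=\int\eta^2e^{\la_0y}$. The derivative of the weight cancels the term $\omega\Lambda\eta$, and
\[
\cG_s=\int\Big[-3\la_0\eta_y^2-\la_0(\rho_1-\la_0^2)\eta^2+2\tilde a\eta(\eta_y+\la_0\eta)+2(\alpha\cdot\Phi+f)\eta\Big]e^{\la_0y}.
\]
By \eqref{trap}, $\|\eta_i\|_{L^\infty}^4\lesssim m^3$. Hence $|\tilde a|\lesssim e^{-|y|}+m^3$, and $m^3=o(\la_0)$. Since $e^{\la_0y}\le1+e^{y/B}$, we obtain
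\begin{equation}\label{far}
\cG_s+\frac{\la_0}2\int(\eta_y^2+\eta^2)e^{\la_0y}\lesssim m^{-C}\big(\|\eta\|_1^2+\Delta^2\big).
\end{equation}
Set $\cH=\la_0^{-N/2}\cF+\cG$. It tends to $0$ as $t\to0$. By \eqref{near} and \eqref{far},
\begin{equation}\label{H}
\cH_s+c\la_0\cH\lesssim m^{-C}\Delta^2,\qquad|\alpha_1-\alpha_2|\lesssim m^{N/2}\cH^{1/2}+m^{N-C}\Delta .
\end{equation}

We also have
\begin{equation}\label{DeltaA}
\Delta(t)\lesssim m^{-C}A(\sigma_1(t)).
\end{equation}
Indeed, $u_2$ reaches the position $\sigma_1(t)$ at a time $\tilde t\approx t$ with $|\tilde t-t|\le\tau A$. There $|\Gamma_2(\tilde t)-\Gamma_1(t)|\lesssim A$, and $|\partial_t\Gamma_2|\lesssim m^{-C}$ between $t$ and $\tilde t$.

{\bf step 2} The parameters at equal positions. Let $X=(D,t,g)$, and write \eqref{red} as $X'=\mathbf F(\sigma,X)$. For a trapped solution, $X_t-\sigma_t\mathbf F=M(t,\Gamma)\alpha$, where the matrix $M$ and its first derivatives are $O(m^{-C})$. Put
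\[
\mathbf R_i(\sigma)=\int_0^{t_i(\sigma)}M(t,\Gamma_i)\alpha_i\,dt,\qquad\text{so that}\qquad(X_i-\mathbf R_i)'=\mathbf F(\sigma,X_i).
\]
Let $\varrho(\sigma)=\sup_{(x_0,\sigma]}(\tau^{-1}+m^{-2})|\mathbf R_1-\mathbf R_2|$. Then $\varrho\lesssim m^{N-C}$. Moreover, with $t_-=\min_it_i(\sigma)$, \eqref{H} and \eqref{DeltaA} give
\begin{equation}\label{R}
|\mathbf R_1-\mathbf R_2|(\sigma)\lesssim m^{N-C}A(\sigma)+\int_0^{t_-}m^{N/2-C}\cH^{1/2}dt .
\end{equation}
The first term includes the integral between $t_1(\sigma)$ and $t_2(\sigma)$.

Lemma \ref{le:normal} gives $\mu_1-\mu_2=m(D_1-D_2)+o(m)A$. We integrate the equations for $g$ and $t$ in \eqref{normal} from $x_0$, where $g_i\to g_0$ and $t_i\to0$:
\begin{align*}
|g_1-g_2|&\lesssim m^{2-3\epsilon}\big(o(1)A+\varrho\big),\\
|t_1-t_2|/\tau&\lesssim\sup_{(x_0,\sigma]}|D_1-D_2|+o(1)A+\varrho .
\end{align*}
Let $\hat D$ be the first component of $X_1-X_2-\mathbf R_1+\mathbf R_2$. These bounds, \eqref{eqD} and $m^{4-3\epsilon}\le k$ yield
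\begin{equation}\label{Dhat}
A\lesssim\sup_{(x_0,\sigma]}|\hat D|+\varrho,\qquad
|\hat D'-\gamma\hat D|\lesssim(d|\gamma|+k)A+(|\gamma|+k)\varrho .
\end{equation}
The function $\hat D$ is bounded, and $A$ and $\varrho$ are nondecreasing. Integrate forward from $x_0$ if $\gamma<0$, and backward from $\sigma$ if $\gamma>0$. Since $d+\int_{x_0}^{\sigma_0}k$ is small,
\begin{equation}\label{Arho}
A\lesssim\varrho\quad\text{if }\gamma<0,\qquad A\lesssim|\hat D|+\varrho\quad\text{if }\gamma>0 .
\end{equation}

{\bf step 3} The case $\gamma<0$. By \eqref{Arho}, $A\lesssim m^{N-C}$. Fix a large $C_1$ depending only on $\nu$. Since $N$ is large, $A_*=\sup_{(x_0,\sigma_0]}m^{-C_1}A$ is finite. By \eqref{DeltaA}, we can integrate \eqref{H} from $s=-\infty$, and we get $\cH\lesssim A_*^2$. Then \eqref{R} and \eqref{Arho} give $A\lesssim m^{N/2-C}A_*$. For $\sigma_0$ close to $x_0$, this implies $A_*\le\frac12A_*$. Hence $A=\Delta=\cH=0$, and $u_1=u_2$.

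{\bf step 4} The case $\gamma>0$. Here $\nu\ge1$, so $\omega=o(\la_0)$. Multiply the first inequality of \eqref{H} by $\la_0^{C_1}$. The derivative of this factor is absorbed by the term $c\la_0\cH$. Integration gives $\cH(t)\lesssim m^{-C}A^2(\sigma)$ for $t\le t_-$. By \eqref{R}, $\varrho\lesssim m^{N/2-C}A=o(1)A$. Now \eqref{Arho} shows that $A\approx|\hat D|\approx|D_1-D_2|$, which proves \eqref{lip}. Finally, \eqref{Dhat} gives $|\hat D'|\le(2\gamma+Ck)|\hat D|$, which proves \eqref{lower}.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
Let $u$ be a positive minimal solution with residue $u^*$ and a nonresonant speed. By Proposition \ref{pr:sharp}, it is trapped with $g_0=\lim g$, and $D\to0$. By Proposition \ref{pr:diff}, it is one of the solutions of Proposition \ref{pr:exist}. In particular,
\[
E(u)=E(u^*)+\kappa^{-2}\lim_{t\downarrow0}g .
\]
So prescribing the energy is the same as prescribing $\lim g$. Part (i) now follows from Propositions \ref{pr:exist} and \ref{pr:sharp}. Uniqueness for $\gamma<0$ follows from Proposition \ref{pr:diff}.

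Let $\gamma>0$. Let $\cM(\sigma_0)$ be the set of $u\in\cM$ trapped on $(x_0,\sigma_0]$ with $|D(\sigma_0)|\le d/4$. By Propositions \ref{pr:exist} and \ref{pr:diff}, $u\mapsto D(\sigma_0)$ is a bijection from $\cM(\sigma_0)$ onto $[-d/4,d/4]$. By \eqref{lip}, for small $t$, $u(t)$ depends continuously on $D(\sigma_0)$ in the weak $L^2$ topology. The mass is fixed, so the dependence is strongly continuous.

Thus $\cM(\sigma_0)$ is a closed arc. By \eqref{scalar} and \eqref{lip}, it is a subarc of the interior of $\cM(\sigma_0')$ when $\sigma_0'$ is close enough to $x_0$. Every element of $\cM$ lies in $\cM(\sigma_0')$ for all $\sigma_0'$ close to $x_0$. Hence $\cM$ is the union of an increasing sequence of arcs, each in the interior of the next, and can be parametrized by $\RR$. \qed

\section{Proof of the corollaries}

\subsection{Proof of Corollary \ref{co:2}}
Integrate \eqref{abel} from $x_0$ and use \eqref{clock}. This gives the necessity in (i) and (ii). Conversely, the stated conditions provide a clock for which
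\[
\mu_1=\frac\kappa2\int_{x_0}^xu^*+\frac{g_0}2\int_{x_0}^xm^3\sim m .
\]
This function satisfies \eqref{approx}, so Lemma \ref{le:shadow} applies. Part (iii) follows from (ii) and Lemma \ref{le:flat}(ii). \qed

\subsection{Proof of Corollary \ref{co:1}}
It suffices to treat positive solutions. No speed is resonant. If $\nu>\frac12$, a solution of \eqref{abel}--\eqref{crit} behaves like a power of $|x|$, and so $(\bar\mu^{-2})'=-g_0+O(|x|^{-j})$ for all $j$. This forces $\nu=1$ and $g_0=\ell$. For these values, $\cM$ is a curve by Corollary \ref{co:2} and Theorem \ref{th:1}, and $\gamma\sim1/|\sigma|$.

{\bf step 1} The asymptotic position. By interpolation and Taylor's formula in $t$, as in Lemma \ref{le:flat}, the $p_j$ are smaller than any power of $m$ on $\Omega$. Let $r=1/\la$. Up to errors $O(m^{N-C})$, the parameters of a trapped solution satisfy \eqref{red} with $p=0$:
\begin{equation}\label{auto}
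r'=-g+r^{-2}\phi_1(r^{-1},g),\qquad g'=r^{-5}\phi_2(r^{-1},g),\qquad t'=r^{-2}.
\end{equation}
The functions $\phi_1,\phi_2$ are smooth and do not depend on $u^*$. Hence $g=\ell+O(|\sigma|^{-4})$, and there is a number $x^*(u)$ such that
\[
\sigma+r/\ell=x^*(u)+O(|\sigma|^{-1}),
\]
uniformly for trapped solutions. So $x^*$ is continuous on $\cM(\sigma_0)$, and
\[
x^*(u)=|\sigma_0|\big((1+D(\sigma_0))^{-2}-1+o(1)\big).
\]
Letting $\sigma_0\to-\infty$, we see that $x^*$ maps $\cM$ onto $\RR$.

{\bf step 2} Comparison. Consider two positive minimal solutions of speed $(1,\ell)$ with the same $x^*$, each with residue $u^*$ or $0$. Set
\[
\tilde A(\sigma)=\sup_{\sigma'\le\sigma}\big(|r_1-r_2|+|\sigma'|^2|g_1-g_2|\big)(\sigma').
\]
Integration of \eqref{auto} from $-\infty$ gives $\tilde A\lesssim|\sigma|^{-1}\tilde A+m^{N-C}$. The parameters of the two solutions therefore differ by $O(m^{N-C})$, at equal positions and hence at equal times.

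If both residues are $u^*$, then \eqref{lower} gives $A(\sigma_0)\lesssim m^{N-C}|\sigma|^3\to0$, so the solutions coincide. Thus $x^*$ is injective on $\cM$.

Now take $u\in\cM$, and take for the second solution the translate $S_\ell(\cdot,\cdot-x_1)$ with the same $x^*$. There is exactly one, because $x^*(S_\ell(\cdot,\cdot-x_1))=x^*(S_\ell)+x_1$. The scales and positions differ by $o(\la)$, so $u(t)-S_\ell(t,\cdot-x_1)\to u^*$ in $L^2$. This convergence determines $x_1$. Finally, any solution with this property is minimal, and it is positive with speed $(1,\ell)$ by \eqref{bubble}. It therefore belongs to $\cM$. \qed

\appendix

\section{Proof of Lemma \ref{le:decay}}\label{app:A}

Let $v$, $F$ and $w=v-F$ be $u$, $z$ and $u-z$, rescaled by $\la_0$ around $\sigma$. Then $w\to Q$ in $H^1$, $\|F\|_{L^\infty}\lesssim\la_0^{1/2}$, $\|F_y\|_{L^\infty}\lesssim\la_0^{3/2}$, and
\[
v_s=\omega\Lambda v+\rho v_y-(v_{yy}+v^5)_y .
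\]
Let $\Theta(r)=(1+e^{-r})^{-1}$. For $R\ge0$, let $\phi=\Theta\big(\frac2B(y+\frac s2-R)\big)$. Then $|\phi_{yyy}|\le4B^{-2}\phi_y$.

{\bf step 1} Local smoothing ahead of the bubble. Kato's identity reads
\[
\frac d{ds}\int v^2\phi=\int\Big[-3v_y^2-(\rho-\tfrac12+\omega y)v^2+\tfrac53v^6\Big]\phi_y+\int v^2\phi_{yyy}.
\]
For $y$ larger than a fixed constant, $|v|$ is small and $\omega y>0$. On the complement, $(1+|y|)\phi_y\lesssim e^{(s-2R)/B}$. Hence
\begin{equation}\label{kato}
\frac d{ds}\int v^2\phi+\frac14\int(v_y^2+v^2)\phi_y\lesssim e^{(s-2R)/B}\|v\|_{L^2}^2 .
\end{equation}
Take $R=0$. We find that $v$ and $v_y$ are square integrable on the strip $\Sigma=\{|y+s/2|\le2,\ s\le s_0\}$, for some $s_0$. The same computation applies to a rescaled solution of the Airy equation, with a bound by its $L^2$ norm.

{\bf step 2} A Strichartz bound. Let $\tilde u=\chi(y+s/2)u$. It solves \eqref{kdv} with a source whose rescaled form is
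\[
(\tfrac12-\omega y-\rho)\chi'v+\chi'''v+\chi'v^5+\big(3\chi'v_y+(\chi^5-\chi)v^5\big)_y=:f_0+\partial_yf_1 .
\]
Here $f_0,f_1$ are supported in $\Sigma$ and belong to $L^2(\Sigma)$.

Let $\mathcal X=L^5_xL^{10}_t\cap L^6_tL^\infty_x$. The Airy group maps $L^2$ into $\mathcal X$, by \cite{KPV} and the decay $|t|^{-1/3}$ of its kernel. By \cite{KPV} again,
\[
\Big\|\int e^{t\partial_x^3}\partial_xG\,dt\Big\|_{L^2}\lesssim\|G\|_{L^1_xL^2_t}.
\]
The dual of the Airy bound of step 1 is the same estimate for the source above, with $\|(f_0,f_1)\|_{L^2(\Sigma)}$ on the right. Under a partition of time, the squares of both source norms are superadditive. The fifth power of the $L^5_xL^{10}_t$ norm and the sixth power of the $L^6_tL^\infty_x$ norm are subadditive. The Christ--Kiselev lemma \cite{CK,MR} therefore gives the retarded estimates. On $[t_1,t_0]$,
\[
\|\tilde u\|_{\mathcal X}\lesssim\|e^{-(t-t_1)\partial_x^3}\tilde u(t_1)\|_{\mathcal X}
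+\|(f_0,f_1)\|_{L^2(\Sigma\cap\{t\le t_0\})}+\|\tilde u\|_{L^5_xL^{10}_t}^5 .
\]

The cutoff sits at $x=\sigma+\la_0|s|/2$, which tends to $x_0$. Indeed, $\la_0|s|$ tends to $0$ if $\nu<\frac12$, is constant if $\nu=\frac12$, and is equivalent to $\frac{2\nu-1}{3\nu-1}|\sigma|$ if $\nu>\frac12$. Hence $\tilde u(t_1)\to\mathbf 1_{x>x_0}u^*$ in $L^2$. The first two terms on the right are thus small for small $t_0$, uniformly in $t_1$. A continuity argument gives
\begin{equation}\label{stri}
\int_0^{t_0}\|\tilde u(t)\|_{L^\infty}^6dt<\infty .
\end{equation}

{\bf step 3} Exponential decay. Let $G(F,w)=\frac16((F+w)^6-F^6)-F^5w$. Then
\begin{equation}\label{katow}
\begin{aligned}
\frac d{ds}\int w^2\phi={}&\int\Big[-3w_y^2-(\rho-\tfrac12+\omega y)w^2+2(w\partial_wG-G)\Big]\phi_y\\
&+\int w^2\phi_{yyy}-2\int F_y\,\partial_FG\,\phi .
\end{aligned}
\end{equation}
We have $|w\partial_wG-G|\lesssim(F^4+w^4)w^2$ and $|\partial_FG|\lesssim(|F|^3+|w|^3)w^2$. All terms but the last are treated as in \eqref{kato}. For $y\le|s|/2$, we have $\phi\lesssim\phi_y$, and the last term is absorbed because $F_y$ is small. For $y\ge|s|/2$, we have $u=\tilde u$. Hence
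\[
\frac d{ds}\int w^2\phi+\frac18\int(w_y^2+w^2)\phi_y\lesssim e^{(s-2R)/B}+\la_0^3\big(1+\|\tilde u\|_{L^\infty}^3\big)\int w^2\phi .
\]
The last coefficient is integrable in $s$ by \eqref{stri}, and $\int w^2\phi\to0$ as $s\to-\infty$. Gronwall's lemma gives
\[
\int w^2\phi+\int_{-\infty}^s\int w_y^2\phi_y\lesssim e^{(s-2R)/B},
\]
uniformly in $R$. Multiply by $e^{(2R-s)/B}$ and let $R\to\infty$. This proves the bounds of the lemma for $w$, and hence for $\eta$. \qed

\section{Proof of Lemma \ref{le:mono}}\label{app:B}

We use two published estimates, both valid under \eqref{orth}. The first is $(L\eta,\eta)\gtrsim\|\eta\|_{H^1}^2$; see \cite[Lemma 2.1]{MMR1}. The second is the localized virial estimate \cite[Lemma 3.4]{MMR1}, which rests on \cite{MM}: there is $c>0$ such that, for all large $B$,
\begin{equation}\label{virial}
\int_{|y|<B/2}\mathfrak q(\eta)\ge c\int_{|y|<B/2}(\eta_y^2+\eta^2)-\frac1B\int\eta^2e^{-|y|/2},
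\end{equation}
where $\mathfrak q(\eta)=3\eta_y^2+\eta^2-5Q^4\eta^2+20yQ^3Q'\eta^2$. The computations below are justified by the smoothing of the Airy flow in exponentially weighted spaces \cite{Kato}.

{\bf step 1} The functional. Choose smooth functions $\psi_0,\varphi_0$ with $\psi_0'\ge0$ and $\varphi_0'>0$, both equal to $e^y$ for $|y|\ge1$, and such that $\psi_0=1$ and $\varphi_0=1+y$ for $|y|\le\frac12$. Let $\psi=\psi_0(y/B)$, $\varphi=\varphi_0(y/B)$ and
\[
\cF_0=\int\psi(\eta_y^2-5Q^4\eta^2)+\varphi\eta^2 .
\]
Then $\cF_0\approx\|\eta\|_1^2$ for large $B$. To see this, take a quadratic partition of unity at $|y|\approx\sqrt B$. On the inner piece, $\varphi=1+O(B^{-1/2})$ and \eqref{orth} holds up to exponentially small errors, so the coercivity of $L$ applies. On the outer piece the potential is negligible. The localization error is $O(B^{-1})\|\eta\|_0^2$.

{\bf step 2} Modulation. Differentiate \eqref{orth} and use $LQ'=0$. With constants independent of $B$,
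\[
|\alpha|\lesssim\|\eta\|_0+\|f\|_0,\qquad|\alpha_b|\lesssim d_0\|\eta\|_0+\|f\|_0 .
\]
Also $\|(a\eta)_y\|_0\lesssim d_0\|\eta\|_1$. We can therefore write
\[
\eta_s=(L\eta)_y+\alpha_\la\Lambda Q+\alpha_\sigma Q'+\omega\Lambda\eta+\tilde f,\qquad\|\tilde f\|_0\lesssim_Bd_0\|\eta\|_1+\|f\|_0 .
\]

{\bf step 3} The main terms. After integration by parts, the contribution of $(L\eta)_y$ to $(\cF_0)_s$ has the density $-B^{-1}\mathfrak q(\eta)$ on $|y|<B/2$. On $|y|>B/2$, its density is
\[
-3\psi'\eta_{yy}^2-(3\varphi'+\psi'-\psi''')\eta_y^2-(\varphi'-\varphi''')\eta^2+O(e^{-|y|})(\eta_y^2+\eta^2).
\]
We have $\varphi'\approx B^{-1}e^{y/B}$ and $|\psi'''|+|\varphi'''|\lesssim B^{-2}\varphi'$. By \eqref{virial}, the total is at most $-cB^{-1}\|\eta\|_1^2$.

For $\Phi=\Lambda Q$ and for $\Phi=Q'$, the conditions \eqref{orth} give $(L\eta,\Phi)=(y\eta,\Phi)=0$. So the terms in $\alpha_\la$ and $\alpha_\sigma$ contribute $O(e^{-B/4}|\alpha|\|\eta\|_1)$. We fix $B$ large. The first three terms of the equation then contribute at most $-c\|\eta\|_1^2+C\|f\|_0^2$ to $(\cF_0)_s$.

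Their contribution to the derivative of $\int\eta_y^2e^{y/B}$ is at most
\[
-\frac3B\int\eta_{yy}^2e^{y/B}+C\|\eta\|_1^2+C\|f\|_0^2 .
\]
Set $\cF=\cF_0+c_1\int\eta_y^2e^{y/B}$ with $c_1>0$ small. The three terms contribute at most $-c\|\eta\|_2^2+C\|f\|_0^2$ to $\cF_s$.

{\bf step 4} The remaining terms. The contribution of $\tilde f$ is $O(\|\eta\|_2\|\tilde f\|_0)$, which is acceptable for small $d_0$. That of $\omega\Lambda\eta$ is
\[
-\omega\int y\Big[\Big(\psi'+\frac{c_1}Be^{y/B}\Big)\eta_y^2+\varphi'\eta^2\Big]+O(\omega\|\eta\|_1^2).
\]
The part $y>0$ has a favorable sign. The part $-c_2/\omega<y<0$ is absorbed if $c_2$ is small. For $y<-c_2/\omega$, we use $\omega|y|e^{y/B}\lesssim e^{-c/\omega}e^{y/(2B)}$. This proves the lemma. \qed

\end{document}
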